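\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\CC}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\Af}{\mathbf A}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\M}{\overline{\mathcal M}}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\p}{\partial}
\newcommand{\RG}{R\pi_*}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\Crit}{\operatorname{Crit}}
\newcommand{\Bez}{\operatorname{Bez}}
\newcommand{\Td}{\operatorname{Td}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\st}{\operatorname{st}}
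\newcommand{\wt}{\operatorname{wt}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\KS}{\operatorname{KS}}
\newcommand{\sect}[1]{\par\bigskip{\large\bf #1}\par\nobreak\medskip}
\newcommand{\pt}[1]{\par\medskip{\bf #1}}

\begin{document}

\title[Landau -- Ginzburg invariants and Virasoro constraints]
{Landau -- Ginzburg invariants and Virasoro constraints without semisimplicity}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Givental proved the Virasoro constraints for semisimple conformal Frobenius
structures. We remove the semisimplicity hypothesis for Landau -- Ginzburg
orbifolds. For every quasi-homogeneous isolated singularity and every finite
group of diagonal symmetries containing the grading element, the total potential
of the algebraic Fan -- Jarvis -- Ruan -- Witten theory satisfies the Virasoro
constraints in all genera and with all insertions, broad and odd ones included.
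This proves the conjecture of He and Shen for the theory of Polishchuk and
Vaintrob. The constraints come from the residue theorem for a single $1$-form on
a derived moduli space of curves with a meromorphic vector field.
\end{abstract}

\maketitle

\sect{1. Landau -- Ginzburg invariants.}

Let $W(\xi_1,\dots,\xi_N)$ be a complex polynomial with an isolated critical
point, quasi-homogeneous of weight $1$ for rational weights $0<q_j<1$. Let $G$ be
a finite group of diagonal symmetries of $W$ containing
$J=\operatorname{diag}(e^{2\pi iq_j})$. Together with the one-parameter group of
weights $q_j$, it generates a group $\Gamma$. The formula
$W(\gamma\xi)=\chi(\gamma)W(\xi)$ defines a character $\chi$ of $\Gamma$ with
kernel $G$. The {\em conformal dimension} is $D=\sum(1-2q_j)$.

For $\gamma=\operatorname{diag}(e^{2\pi i\theta_j})\in G$, $0\le\theta_j<1$, let
$U_\gamma$ be the fixed subspace, $N_\gamma$ its dimension, $d\xi$ its coordinate
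volume form, and $W_\gamma=W|_{U_\gamma}$. The {\em state space} is
\[ H=\bigoplus_{\gamma\in G}H_\gamma,\qquad H_\gamma=(\Jac(W_\gamma)\,d\xi)^G .\]
The sector $H_\gamma$ has parity $N_\gamma$ and is called {\em broad} if
$N_\gamma>0$. The unit $\one$ spans $H_J$. If $a\in H_\gamma$ has weight $\wt a$,
the weight of $d\xi$ included, its Hodge bidegree is
\[ d(a)=\sum_j(\theta_j-q_j)+N_\gamma-\wt a,\qquad
   \bar d(a)=\sum_j(\theta_j-q_j)+\wt a .\]

A {\em spin curve} is a balanced twisted nodal curve $\C$ with markings
$S=s_1+\dots+s_n$, a representable $\Gamma$-torsor $\cP$, and an isomorphism
$\chi(\cP)\simeq\omega_\C(S)$. Let $V=\bigoplus V_j$ be the associated bundle
with fiber $\CC^N$. We denote the projection of any family of curves by $\pi$.
Stable spin curves of genus $g$ with monodromies $\gamma_1,\dots,\gamma_n$ form a
smooth proper Deligne -- Mumford stack $B$. The map $\st:B\to\M_{g,n}$ is flat
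and quasi-finite.

If $\varphi$ is a section of $V$, then $W(\varphi)$ is a section of
$\omega_\C(S)$ whose residues add up to $w=\sum W_{\gamma_i}(\varphi(s_i))$. So
the residue theorem gives a canonical null-homotopy $\sigma$ of $-w$ on the total
space of the complex $\RG V$. Following \cite{PV}, choose a resolution
$\beta:E_0\to E_1$ of $\RG V$ by vector bundles such that, on $Y=\Tot E_0$, the
evaluation map
\[ Y\to B\times U,\qquad U=\prod_i[U_{\gamma_i}/G], \]
is smooth, and $\sigma$ is represented by a section $\alpha$ of $E_1^\vee$ with
$\lan\alpha,\beta\ran=-w$. The Koszul matrix factorization $\{\alpha,\beta\}$ is
supported on $B\subset Y$. Its Chern character \cite{KP} lies in the
hypercohomology of $(\Omega_Y^\bullet,-dw\wedge)$ with support in $B$. For
$a=a_1\otimes\dots\otimes a_n$, $a_i\in H_{\gamma_i}$, put
\[ c(a)=\int_{Y/B}\Td(E_1)\,\ch\{\alpha,\beta\}\wedge\ev^*a,\qquad
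   \Lambda_{g,n}(a)=\frac{|G|^g}{\deg\st}\ \st_*c(a),\]
and $\Lambda_{g,n}(a)=0$ if $B$ is empty. These classes form a cohomological
field theory with unit $\one$ and non-degenerate pairing
$(a,a')=\Lambda_{0,3}(a,a',\one)$. It is the algebraic version of the theory of
\cite{FJR}, constructed by Polishchuk and Vaintrob \cite{PV}. The formula above
is the form it takes after Riemann -- Roch for matrix factorizations
\cite{CF,FK,CKS}. The correlators and the {\em total potential} are
\[ \Big\lan\prod\tau_{k_i}(a_i)\Big\ran_g=\int_{\M_{g,n}}\Lambda_{g,n}(a)\prod\psi_i^{k_i},
\qquad
\D_{W,G}=\exp\sum_{g,n}\frac{\hbar^{g-1}}{n!}
\Big\lan\Big(\sum_k\tau_k(t_k)\Big)^n\Big\ran_g .\]
Unstable correlators are zero.

\pt{1.1.} {\em Remark.} Normalizations in the literature differ by a factor
$C^{g-1}$ and by rescaling the homogeneous parts of the sectors, with $\one$
fixed. Such {\em rescalings} do not affect the constraints below.

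\sect{2. Virasoro constraints.}

Let $\mu=d-D/2$ be the Hodge grading operator. Put $b(a)=d(a)+(1-D)/2$ and
$(x)_k=x(x+1)\cdots(x+k-1)$. The operators
\[ L_m(z^ka)=(k+b(a))_{m+1}\,z^{k+m}a,\qquad m\ge-1,\]
are infinitesimal symplectic transformations of $H[z,z^{-1}]$. They are those of
\cite[Theorem 8.1]{Gi} with $\rho=0$, the sign of $\mu$ being fixed by this
formula. Quantize them as in \cite{Gi}, with the dilaton shift, and put
\[ \cL_m=\hat L_m+\frac{\delta_{m,0}}4\operatorname{str}\Big(\frac14-\mu^2\Big).\]

\pt{2.1. Theorem.} {\em For every pair $(W,G)$ and all $m\ge-1$,
\[ \cL_m\,\D_{W,G}=0 .\]
The same holds with the grading $\bar d$ in place of $d$.}

\medskip

The case $m=-1$ is the string equation, and $2\cL_0$ is the commutator of $\cL_1$
and $\cL_{-1}$ (see \cite{Ge}). So it suffices to treat $m\ge1$. Let
$\sum e_\nu\otimes e^\nu$ be the bivector inverse to the pairing, written in a
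homogeneous basis, and let $b_\nu=b(e_\nu)$. Write
$\tau_I=\prod_{i\in I}\tau_{k_i}(a_i)$ for $I\subset[n]=\{1,\dots,n\}$. With the
Koszul sign rule understood, the constraint with $m\ge1$ reads
\begin{equation}\label{vir}
\begin{split}
\Big(\frac{3-D}2\Big)_{m+1}\lan\tau_{m+1}(\one)\,\tau_{[n]}\ran_g
={}&\sum_i(k_i+b(a_i))_{m+1}\lan\tau_{k_i+m}(a_i)\,\tau_{[n]\setminus i}\ran_g\\
&+\frac12\sum_{k+l=m-1}\sum_\nu(b_\nu)_{k+1}(1-b_\nu)_{l+1}\,\Xi^\nu_{k,l},
\end{split}
\end{equation}
where
\[ \Xi^\nu_{k,l}=\lan\tau_k(e_\nu)\tau_l(e^\nu)\tau_{[n]}\ran_{g-1}
+\sum_{g'+g''=g,\ I'\sqcup I''=[n]}
\lan\tau_k(e_\nu)\tau_{I'}\ran_{g'}\lan\tau_l(e^\nu)\tau_{I''}\ran_{g''}.\]
Both sides vanish unless $2g-2+n>0$. We prove (\ref{vir}) in sections 3 -- 7 and
pass to $\bar d$ in section 8.

\pt{2.2.} {\em Remarks.} (a) When the Frobenius structure on $H$ is generically
semisimple, the theorem follows from Givental's constraints
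\cite[7.7, 8.1]{Gi} and Teleman's classification \cite{Te}. The general statement
was conjectured by He and Shen \cite{HS}. They proved it for invertible
polynomials with the maximal group, for some polynomials in two variables, and
for certain Calabi -- Yau pairs.

(b) In Gromov -- Witten theory, semisimplicity was removed for curves by Okounkov
and Pandharipande \cite{OP}. Recent preprints treat complete intersections
\cite{OA} and all smooth projective varieties \cite{LW}. The plan of comparing an
integral over the universal curve with a sum over nodes, by evaluating one trace
in coherent cohomology in two ways, is that of Liu and Wang \cite{LW}. It has a
physical ancestor in the contact term argument of E. and H. Verlinde \cite{VV}.
We use no results of these papers, nor the Witten -- Kontsevich theorem.

(c) The theorem concerns the algebraic theory. That theory agrees with the
analytic one of \cite{FJR} on non-broad insertions \cite{CLL}; we do not compare
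the two on broad ones. Hybrid models are not treated.

\pt{2.3.} {\em Example.} Let $W$ be the equation of a smooth plane curve of
degree at least $4$, and $G=\lan J\ran$. The odd part of $H$ is the first
cohomology of the curve, so the Frobenius structure is nowhere semisimple. The
pair is not Calabi -- Yau, and it belongs to none of the cases listed in 2.2(a).

\sect{3. Traces and loop spaces.}

From now on push-forwards, fiber products and zero loci are derived. For a
perfect complex $E$ of amplitude $[0,1]$, the total space
$\Tot E=\Spec\operatorname{Sym}E^\vee$ is quasi-smooth over the base. We write
homotopies as in a differential graded algebra: a null-homotopy of $f$ is an
element $e$ with $\p e=f$. Cotangent complexes are denoted by $\mathbb L$.

\pt{3.1.} {\em Duality.} We use the following standard facts (see
\cite{GR,AG}). The dualizing complex of a quasi-smooth Deligne -- Mumford stack
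$X$ is $\omega_X=K_X[\operatorname{vdim}X]$, where $K_X=\det\mathbb L_X$. For a
zero locus in a smooth stack this is the self-duality of the Koszul complex. A
morphism $f:X\to X'$ has a trace from the cohomology of $\omega_X$ with $f$-proper
supports to that of $\omega_{X'}$. Traces compose, commute with quasi-smooth base
change, and commute with coboundaries in local cohomology. The same holds
relative to a ring $\CC[t]/(t^M)$.

Determinants are graded lines, and we usually omit their shifts. Apart from the
Koszul rule, signs arise from conventions such as the identification of
$\det(E^\vee)$ with $(\det E)^{-1}$. Each such sign depends only on the ranks of
the bundles involved and is multiplicative under direct sums. It is therefore a
character of these ranks.

\pt{3.2.} {\em Loop spaces.} For a smooth stack $B$ put $\Pi B=\Tot(T_B[-1])$. Its
dualizing complex has a canonical trivialization $\vol_B$. If $B$ is a proper
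Deligne -- Mumford stack, functions on $\Pi B$ are the elements of
$\bigoplus H^q(B,\Omega^p)$, and the trace of $f\vol_B$ is $\int_Bf$. Any object
pulled back from $B$ has a tautological infinitesimal automorphism over $\Pi B$,
its Kodaira -- Spencer class. We choose conventions so that it acts on a line
bundle by $c_1$.

\pt{3.3.} {\em Example.} Let $B=[\Af^1/\Gm]$, with coordinate $\epsilon$, and let
$B_0=\{\epsilon=0\}$. Then $\Pi B=[\{h\epsilon=0\}/\Gm]$, where the coordinate $h$
is $c_1$ of the universal line bundle, and $\vol_B=d\epsilon\,dh/d(h\epsilon)$.
Over $h\ne0$ the map $\Pi B_0\to\Pi B$ is an isomorphism, and there
\[ \vol_B=\vol_{B_0}/h .\]
This is the self-intersection formula.

\sect{4. Residues on spaces of critical sections.}

In this section we drop the condition $\chi(\cP)\simeq\omega_\C(S)$. Let $\C$ be
a family of marked twisted nodal curves over a quasi-smooth base $B$, and let
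$\cP$ be a $\Gamma$-torsor with
\[ \chi(\cP)=\omega_\C(S)\otimes A^{-1},\]
where the line bundle $A$ is trivialized near the markings and the nodes. Let
$\T$ be the derived dual of $\mathbb L_{\C/B}(S)$, so that $\RG\T[1]$ is the
deformation complex of the marked curve. Suppose that we are also given a section
$v$ of $\T\otimes A$. To these data and to $a\in\bigotimes H_{\gamma_i}$ we attach
a class
\[ r(a)\in H^*(B,\E),\qquad \E=\det\RG V\otimes\det\RG(V\otimes A)^{-1}.\]

Put $V'=V^\vee\otimes\chi(\cP)$. The gradient of $W$ defines a morphism
\[ dW:\ X=\Tot\RG V\longrightarrow X'=\Tot\RG V' .\]
Let $Z$ be its fiber over the zero section. The critical point of $W$ is
isolated and the curves are reduced, so $Z$ coincides with $B$ as a set. Since
$X$ and $X'$ are affine over $B$ and graded by the positive weights $q_j$ and
$1-q_j$, the morphism is finite. Restricting its trace to the zero section we
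obtain
\[ \Res:\ H^*(Z,\cO)\to H^*(B,\ \det\RG V\otimes(\det\RG V')^{-1}).\]
By Serre duality $\det\RG V'=\det\RG(V\otimes A(-S))$. So the line on the right is
$\E\otimes\bigotimes\det U_i$, where $U_i$ is the invariant part of $V$ at $s_i$.
The bundle $U_i$ has fiber $U_{\gamma_i}$ and structure group $G$. Hence $a$
defines a section $\ev^*a$ of $\bigotimes\det U_i^\vee$ over $Z$.

Present the critical scheme $\Crit$ of $W$ by the Koszul algebra
$\CC[\xi,\eta]$, $\p\eta_j=\p W/\p\xi_j$, and put
\[ \varepsilon=\sum q_j\xi_j\eta_j,\qquad \lambda=\sum\eta_j\,d\xi_j-d\varepsilon .\]
Euler's identity says $\p\varepsilon=W$, so $\lambda$ is a cocycle of degree $-1$.
It transforms by $\chi$, and its contraction with the Euler field
$\sum q_j\xi_j\p_{\xi_j}+(1-q_j)\eta_j\p_{\eta_j}$ is zero. Thus it is a section
of $\mathbb L\otimes\chi[-1]$ on $[\Crit/\Gamma]$. The space $Z$ parameterizes
sections of $\cP\times_\Gamma\Crit$, so there is a universal map
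$\varphi:\C\times_BZ\to[\Crit/\Gamma]$. Let $\lambda_\C$ be the component of
$\varphi^*\lambda$ in $\mathbb L_{\C/B}\otimes\chi(\cP)[-1]$. Its contraction with
$v$ takes values in $\omega_\C[-1]$. We define
\[ I=\int_\C\lan v,\lambda_\C\ran\in H^{-2}(Z,\cO),\qquad
   r(a)=\Res\big(e^I\ev^*a\big).\]
Only finitely many powers of $I$ contribute, because $\cO_B$ is bounded. The class
$r$ commutes with quasi-smooth base change and is multiplicative under disjoint
unions of curves.

Suppose now that $\C$ is obtained from $\tilde\C$ by gluing two markings $s_\pm$.
The gluing identifies $U_+$ with $U_-$, and $W_+$ with $-W_-$. Write
\[ dW_+(\xi_+)-dW_+(\xi_-)=M(\xi_+,\xi_-)(\xi_+-\xi_-),\qquad
   \Bez=\det M\ d\xi_+\otimes d\xi_- .\]
The {\em B\'ezoutian} $\Bez$ is a well-defined element of
$\Jac(W_+)d\xi_+\otimes\Jac(W_-)d\xi_-$.

\pt{4.1. Lemma.} {\em If $v$ comes from a vector field on $\tilde\C$ vanishing at
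$s_\pm$, then $r_\C(a)=\pm r_{\tilde\C}(a\otimes\Bez)$. The sign depends only on
the monodromy at the node.}

\medskip

{\em Proof.} The line $\E$ is the same for both curves, and $I$ is pulled back
from $\tilde Z$. The normalization sequence gives
\[ X=\tilde X\times_{U_+\times U_+}U_+,\qquad
   X'=\tilde X'\times_{U_+^\vee\times U_+^\vee}U_+^\vee .\]
Factor $dW$ as $X\to\tilde X\times_{\tilde X'}X'\to X'$. The second arrow is a
quasi-smooth base change of $\tilde X\to\tilde X'$. It has the same zero fiber
$\tilde Z$ and the same residue. The first arrow is a quasi-smooth base change of
the diagonal $U_+\to U_+\times_{U_+^\vee}U_+$. The latter is an inclusion of two
complete intersections in $U_+\times U_+$ whose equations are related by $M$, so
its trace is multiplication by $\det M$ \cite{SS}. The sign is a character of the
ranks which is trivial when $U_+=0$, so it depends only on $\rk U_+$. \qed

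\pt{4.2.} {\em Remark.} The form $\lambda$ is the Liouville form of the shifted
symplectic structure \cite{PTVV} on $\Crit$. For trivial $A$, spaces of sections
of critical loci were used to define virtual classes by Cao and Zhao \cite{CZ}.
What we need from the residue formula is that it makes sense for every $A$.

\sect{5. Comparison with matrix factorizations.}

Let $B$ be as in section 1. Over $\Pi B$ we have the data of section 4, with $A$
trivial and $v$ the Kodaira -- Spencer class.

\pt{5.1. Proposition.} {\em For these data $r(a)=c(a)$, up to a rescaling.}

\medskip

{\em Proof.} {\em Step 1: the universal class.} Let $F$ be a vector bundle on a
smooth base, and $q$ the pairing on $\Tot(F\oplus F^\vee)$. The complex
$(\Omega^\bullet,dq\wedge)$ is exact off the zero section, and its differential
vanishes on the zero section. The normal bundle of the zero section has trivial
determinant. So the trace of the constant $1$ is a class $\vartheta$ of degree
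$2\rk F$ with support in the zero section. On each fiber it is the generator of
the Koszul cohomology, hence it generates the hypercohomology over the Hodge
cohomology of the base.

For the tautological Koszul factorization of $q$, write $\Td(F)\ch=C\vartheta$.
We may compute $C$ over Grassmannians, where it is a power series in the Chern
classes of $F$. Restriction to the zero section gives
$c_{\rm top}(F)=C\cdot\vartheta|_0$. Both $c_{\rm top}(F)$ and $\vartheta|_0$
have degree $2\rk F$, so $C$ is a constant. For $F=\CC$ over a point, both $\ch$
and $\vartheta$ are $\pm$ the class of the area form. By multiplicativity
$C=(\pm1)^{\rk F}$.

\smallskip

{\em Step 2: its pull-back.} We have $X=\{\beta=0\}\subset Y$. Let $Z_1\subset X$
be the zero locus of $\alpha$. Since $\p\sigma$ is pulled back from $U$, the form
$d\sigma$ is a cocycle in
\[ \mathbb L_{X/U}[-1]=[E_1^\vee\to\Omega_{Y/U}].\]
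Its component in $E_1^\vee$ is $\alpha$. Therefore over $Z_1$ it comes from a
section $\Theta$ of $\Omega_{Y/U}[-1]$. In terms of Koszul variables
$\tilde\alpha,\tilde\beta$ with $\p\tilde\alpha=\alpha$ and $\p\tilde\beta=\beta$,
we have locally $\sigma=\lan\alpha,\tilde\beta\ran$ and
$\Theta=\lan d\alpha,\tilde\beta\ran+\lan\tilde\alpha,d\beta\ran$. Thus $\Theta$ is
the null-homotopy of $d\lan\alpha,\beta\ran$ on $Z_1$ which comes from the
vanishing of $dq$ on the zero section. Consequently the cocycle $1$ of Step 1
pulls back to $e^{-\Theta}$, and $\vartheta$ pulls back to the trace of
$e^{-\Theta}$ along $Z_1\to Y$. Here we have passed to forms relative to $U$. This
is allowed because $\ev^*a$ is a top form along $U$.

\smallskip

{\em Step 3: integration along the fibers.} The image of $d\sigma$ in
\[ \mathbb L_{X/B\times U}[-1]=(\RG V(-S))^\vee[-1]=\RG V' \]
is the functional $\dot\varphi\mapsto\pm\int_\C dW(\varphi)\dot\varphi$. So $Z$ is
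the zero locus in $Z_1$ of the vertical part $\Theta'$ of $\Theta$, which is a
section of $\Omega_{Y/B\times U}[-1]$. Over $Z$ the section $\Theta$ comes from a
section $\Theta_B$ of $\Omega_B[-1]$.

Integration along $Y\to B$ sees only the part of $e^{-\Theta}$ of top vertical
degree. That part is $e^{-\Theta_B}$ times the product of the components of
$\Theta'$. Multiplication by this product is the pull-back of the trace of the
zero section of $\Tot\Omega_{Y/B\times U}[-1]$. Composed with the trace of
$Z_1\to X$, it gives the pull-back under $dW$ of the trace of the zero section of
$X'$. That trace, followed by integration along $X'\to B$, is the identity. By the
projection formula for $dW$,
\[ c(a)=\pm\Res\big(e^{-\Theta_B}\ev^*a\big).\]

\smallskip

{\em Step 4: $\Theta_B=\pm I$.} Take all forms relative to the evaluation map
$Z\to\prod[\Crit(W_{\gamma_i})/G]$. Let $\lambda_Z$ be the component of
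$\varphi^*\lambda$ along $Z/B$. The restrictions of $\varphi^*\lambda$ to the
markings are pulled back by the evaluation map, so they now vanish. Hence
$\int_\C\lambda_Z$ is defined, as a section of $\mathbb L_{Z/B}[-2]$. Denote by
$\KS$ the connecting maps $\mathbb L_{\cdot/B}\to\Omega_B[1]$.

Over $Z$ the form $d\sigma$ has two null-homotopies, up to a common sign. The
first, $\int_\C\eta\,d\varphi$, exists only relative to $B$; it is the one which
defines $\Theta_B$. The second, $d\int_\C\varepsilon$, is absolute; it comes from
$\p\varepsilon=W$. Their difference is $\int_\C\lambda_Z$. Therefore
\[ \Theta_B=\pm\KS\int_\C\lambda_Z .\]
On the other hand, $\lambda_\C$ and $\lambda_Z$ are the two components of an
absolute form on $\C\times_BZ$ which vanishes on the markings. So
$\KS\lambda_\C+\KS\lambda_Z=0$. The integral of the first term over $\C$ is $I$.

\smallskip

It remains to account for the signs. By Riemann -- Roch and homogeneity of $\Res$,
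\[ -\rk\RG V=D(g-1)+\sum_{i,j}(\theta_j(\gamma_i)-q_j),\]
and only the power $I^p$ with $p=D(g-1)+\sum d(a_i)$ contributes to $r(a)$. The
total sign is a character of $\rk\RG V$, $p$ and $\sum N_{\gamma_i}$. It is
therefore a rescaling. \qed

\pt{5.2.} {\em Averaging.} From now on we normalize $c$ so that $c=r$, and we call
the operation $(|G|^g/\deg\st)\,\st_*$ {\em averaging}. The pull-back under $\st$
of a boundary stratum is the sum of its reduced components, each multiplied by
the product of the orders of the nodes. Spin structures on a smooth curve form a
torsor over $H^1(C,G)$. So with these multiplicities the monodromy at a
non-separating node is equidistributed in $G$; at a separating node it is
determined. Given the monodromy, the spin structure on the normalization and the
gluing isomorphism are equidistributed.

Averaging therefore turns Lemma 4.1 into the following rule. One averages over
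each component of the normalization and contracts at each node with the same
bivector in $H\otimes H$, the sum over the sectors of the mean values of
$\pm\Bez$. Applying the rule to $\Lambda_{0,4}(a,\one,a',\one)=(a,a')$, we find
that this bivector is $\sum e_\nu\otimes e^\nu$.

\sect{6. Vector fields with a pole.}

Fix $g$ and $n$ with $2g-2+n>0$, and insertions $\tau_{k_i}(a_i)$. Let $P$ be the
stack of $n$-pointed spin curves with an extra smooth unmarked point $x$, such
that the curve becomes stable when $x$ is marked. Twisting $V_j$ by $q_jx$
identifies $P$ with the moduli space of stable spin curves with monodromies
$\gamma_1,\dots,\gamma_n,J$. The twist changes neither $\RG V$ nor $\sigma$. So the
proof of 5.1 applies to the $n$-pointed family $\C\to P$, and the average of
$r(a)$ is $\Lambda_{g,n+1}(a\otimes\one)$. Spin structures are \'etale over
twisted curves, so $T_P=\RG\T(-x)[1]$.

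Let $y$ be a second point, which runs over the smooth unmarked locus
$\C^\circ\subset\C$. Let $\Delta\subset\C^\circ$ be the divisor $y=x$, and
$\delta$ the canonical section of $\cO(\Delta)$. On the pull-back of the curve
to $\C^\circ$ put
\[ A=\cO(x-y),\qquad\text{so that}\qquad A_x=T_x(-\Delta),\quad A_y=T_y^{-1}(\Delta).\]
Here $T_x$ and $T_y$ are the tangent lines. If a perfect complex $F$ is a line
bundle near $x$ and $y$, the maps $F\to F(x)\leftarrow F(x-y)$ give
\begin{equation}\label{det}
\det\RG(F\otimes A)\otimes(\det\RG F)^{-1}=F_x\otimes F_y^{-1}\otimes A_x .
\end{equation}
Both sides are canonically trivial along $\Delta$. We normalize this isomorphism,
and (\ref{can}), (\ref{mat}) below, to be the identity there.

Let $v$ be the universal section over $\Tot\RG(\T\otimes A)$. Its value $u=v(y)$
is a section of $T_y\otimes A_y=\cO(\Delta)$. Let $R=\CC[t]/(t^M)$ with $M$ large,
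and define
\[ Q=\{\delta=tu\}\ \subset\ \Tot\RG(\T\otimes A)\times\Spec R .\]
Informally, $Q$ parameterizes vector fields with a pole at $x$ and a zero of
weight $1/t$ at $y$. It is quasi-smooth of virtual dimension $1$ over $R$. The
zero locus of $u$ in $Q$ is
\[ Q^0=\{\delta=u=0\}=\Pi P\times\Spec R .\]

\pt{6.1.} {\em The canonical bundle.} We have
$K_{\C^\circ}=\det\RG\T\otimes T_x^{-1}\otimes T_y^{-1}$. By adjunction and
(\ref{det}),
\begin{equation}\label{can}
K_{Q/R}(\Delta)=K_{\C^\circ}\otimes\det\RG(\T\otimes A)^{-1}\otimes\cO(2\Delta)
=T_x^{-2}(2\Delta)\otimes A_x^{-1}=A_x^{-3}.
\end{equation}

\pt{6.2.} {\em The twisted torsor.} Over $Q$ the bundle $A$ is trivialized modulo
the nilpotent $t$. Any such line bundle has canonical rational powers. Twist $\cP$
to the torsor $\cP_A$ with line bundles $V_{A,j}=V_j\otimes A^{-q_j}$. Then
$\chi(\cP_A)=\omega_\C(S)\otimes A^{-1}$, and $\cP_A=\cP$ away from $x$. Section 4
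now gives a class $r(a)\in H^*(Q,\E)$.

For sufficiently divisible $k$ we have $V_{A,j}^k=\chi(\cP_A)^{kq_j}$. Moreover
$\chi(\cP_A)_x\otimes\chi(\cP_A)_y^{-1}=A_x^{-2}$. So (\ref{det}) gives
\begin{equation}\label{mat}
\E=\bigotimes_j\big(A_x^{-2q_j}\otimes A_x\big)^{-1}=A_x^{-D}.
\end{equation}

\pt{6.3.} {\em The trivialization.} The ratio $\kappa=v(x)/v(y)$ takes values in
$A_x^2$. We claim that it is a well-defined invertible section on $Q$. It suffices
to check this on the hypersurface $\delta=tu$ in the total space of the rank $2$
bundle $\pi_*((\T\otimes A)|_{x+y})$ over $\C^\circ\times\Spec R$. This
hypersurface receives a map from $Q$ and is smooth over $R$, and $u$ is not a zero
divisor on it. In a local coordinate $z$, write $v=f(z)\,e\,\p_z$, where
\[ e=\frac{z-y}{z-x} \]
is a frame of $A$. Let $e_x\in A_x$ be its value at $x$. The equation $\delta=tu$
reads $y-x=tf(y)$, whence
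\[ \kappa=\frac{f(x)}{f(y)}\,e_x^2=\Big(1-t\,\frac{f(y)-f(x)}{y-x}\Big)e_x^2 .\]
This proves the claim. Since $\kappa\equiv1$ modulo $t$, it has rational powers.
On $Q^0$ it equals $1-t\psi_x$.

\medskip

Let $\psi_i$ denote the function on $Q$ by which $v$ acts on the coarse cotangent
line at $s_i$. By (\ref{can}) and (\ref{mat}), the product
\[ \Phi=\kappa^{-(3-D)/2}\ r(a)\ \prod\psi_i^{k_i} \]
takes values in $K_{Q/R}(\Delta)$. Thus $\Phi/u$ is a $1$-form on the virtual
curve $Q$ with a simple pole along $Q^0$. Its {\em total residue} is the trace of
$\Phi|_{Q^0}$, an element of $R$. On $Q^0$ the bundle $A$ is trivial, so we obtain:

\pt{6.4. Proposition.} {\em The averaged total residue of $\Phi/u$ is
\[ \int_{\M_{g,n+1}}(1-t\psi_{n+1})^{-(3-D)/2}\,
\Lambda_{g,n+1}(a\otimes\one)\prod\psi_i^{k_i}.\]
Its coefficient at $t^{m+1}/(m+1)!$ is the left side of $(\ref{vir})$.}

\sect{7. Bridges.}

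The total residue is the trace of the coboundary of
$\Phi/u\in H^{-1}(Q^\times,\omega_{Q/R})$ in $H^0_{Q^0}(Q,\omega_{Q/R})$, where
$Q^\times=Q\setminus Q^0$. We now compute it on $Q^\times$.

A closed point of $Q^\times$ is a point of $P$ together with a non-zero
infinitesimal automorphism of the $n$-pointed curve. Such an automorphism exists
exactly when $x$ lies on a {\em bridge}, that is, on a rational component with two
other special points. These are either a marking $s_i$ and a node, or two nodes.
In $\M_{g,n+1}$ the corresponding loci are the sections and the nodal locus of the
universal curve. They are pairwise disjoint.

Let $\Sigma$ be a reduced component of their preimage in $P$. In the case of two
nodes we pass to the double cover which orders them, and compensate by a factor
$1/2$. Choose the coarse coordinate $z$ on the bridge so that $x=1$ and the other
two special points are $0$ and $\infty$. If one of them is a marking, put it at
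$0$. The rest of the curve is stable, and $\Sigma$ is \'etale over its moduli
space.

\pt{7.1. Lemma.} {\em Over $\Sigma$ we have
$Q^\times=\Pi\Sigma\times\Gm\times\Spec R$. Off the bridge, $v$ is the
Kodaira -- Spencer class. On the bridge, with $\zeta$ the coordinate on $\Gm$,
\[ v=\zeta\,\frac{z-y}{z-1}\,z\p_z,\qquad y=\frac1{1-t\zeta}.\]}

{\em Proof.} Each node of the bridge has a smoothing parameter $\epsilon$, a
section of a line bundle $\mathcal N$ on the formal neighborhood of $\Sigma$. The
cohomology sheaf $\mathcal H^1(\T)$ at this node is $\mathcal N|_{\epsilon=0}$,
and $A$ is trivial there. So we get a map
\[ \RG(\T\otimes A)\to[\cO\stackrel{\epsilon}\to\mathcal N],\]
that is, a map from $Q$ to the loop space of Example 3.3. The preimage of
$\Pi B_0$ consists of curves on which the node persists, with vector fields which
come from the normalization and vanish at both branches. On this preimage
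\begin{equation}\label{wt}
h=-(\psi'+\psi'')/\mathsf r,
\end{equation}
where $\mathsf r$ is the order of the node and $\psi',\psi''$ are the eigenvalues
of $v$ on the two coarse cotangent lines. At closed points of $Q^\times$ exactly
one of these eigenvalues is non-zero. So $h$ is invertible, and by 3.3 the preimage
of $\Pi B_0$ is all of $Q^\times$.

Thus $v$ splits into a vector field on the rest of the curve, which gives the
factor $\Pi\Sigma$, and a multiple $\zeta\,e\,z\p_z$ of the generator on the
bridge. Then $u=\zeta y$, and the equation of $Q$ becomes $y-1=t\zeta y$. \qed

\medskip

The eigenvalues of $v$ on the cotangent lines of the bridge are $\zeta y$ at $0$
and $-\zeta$ at $\infty$. Also $\kappa=y^{-1}e_x^2$. As a rational function, $e$
takes the values $y$ at $0$ and $1$ at $\infty$. The isomorphism (\ref{det}) is
local at $x$, so it can be computed on the bridge alone.

\pt{7.2. Lemma.} {\em Let $F$ be a line bundle on $\PP^1$ and $f$ a frame of $F$
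over $\PP^1\setminus\infty$. Under $(\ref{det})$, the determinant of
$e:\RG F\to\RG(F\otimes A)$ is $f(x)\otimes f(y)^{-1}\otimes e_x$.}

\medskip

{\em Proof.} Since $e(\infty)=1$, neither side changes when $F$ is twisted by
$\cO(\infty)$. So we may assume that $f$ is a global frame. The claim is then the
identity $fe\wedge f=(x-y)\,\frac f{z-x}\wedge f$ in $\det H^0(F(x))$. \qed

\pt{7.3.} {\em The volume form.} Apply the lemma to $f=z\p_z$. It shows that the
frame $e_x^{-3}$ in (\ref{can}) corresponds to $y^{-1}dy\wedge d\zeta$ on the
bridge factor. Divide by $u=\zeta y$ and take the residue along
$y(1-t\zeta)-1=0$. We get $y^{-1}d\zeta/\zeta$, the sign being fixed by the
normalization at $t=0$. By 3.3, each node of the bridge contributes a factor
$1/h$. Hence, writing $r(a)$ in the frame $e_x^{-D}$,
\begin{equation}\label{form}
\frac\Phi u=y^{(1-D)/2}\ r(a)\ \prod\psi_i^{k_i}\ \frac{\vol_\Sigma}{\prod h}\ \frac{d\zeta}\zeta .
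\end{equation}

\pt{7.4. Lemma.} {\em Consider the bridge as a two-pointed curve, with
$a\in H_\gamma$ inserted at $0$ and $a'$ at $\infty$. Then
$r(a\otimes a')=y^{d(a)}\,(a,a')\,e_x^{-D}$.}

\medskip

{\em Proof.} The coarse line bundles of $V_j$ and $V_j'$ have degree $0$ if
$\theta_j=0$, and degree $-1$ otherwise. So $Z$ has fiber $\Spec\Jac(W_\gamma)$
over a classical base. It has no functions of negative degree, and $I=0$.

Multiplication by $e^{-q_j}$ on $V_j$ gives an isomorphism $\cP\to\cP_A$. It
carries the untwisted residue, which is $\Lambda_{0,3}(a,a',\one)=(a,a')$, to the
twisted one, up to three factors.

First, it multiplies $\varphi_j(0)$ by $y^{-q_j}$ and preserves
$\varphi_j(\infty)$. If $a=p(\xi)d\xi$, this gives $y^{-\wt p}$.

Second, it acts on $V_j\otimes A^{1-q_j}$ by $e^{1-q_j}$. On the determinant of the
invariant fiber at $0$ this gives $y$ to the power $\sum_{\theta_j=0}(1-q_j)$. The
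first two factors together make $y^{N_\gamma-\wt a}$.

Third, it trivializes $\E$ by the inverse of the determinant of
$e:\RG V_A\to\RG(V_A\otimes A)$. The coarse bundle of $V_{A,j}$ has the frame
$z^{\theta_j}(e^{-1}dz/z)^{q_j}$ over $\PP^1\setminus\infty$. By Lemma 7.2 the
inverse determinant is $y^{\sum(\theta_j-q_j)}e_x^{-D}$.

The exponents add up to $d(a)$. \qed

\medskip

By 4.1, 7.4 and (\ref{form}), a state $a$ placed at the point $0$ of the bridge
acquires the factor
\[ y^{(1-D)/2+d(a)}=y^{b(a)} .\]

\pt{7.5.} {\em Proof of $(\ref{vir})$.} We first check that the contribution of
$\Sigma$ to the total residue is obtained by integrating (\ref{form}) over
$\Sigma$ and taking the residue at $\zeta=0$. The stack $Q$ is finite over the
hypersurface $Q'=\{\delta=tu\}$ in $\Tot\cO(\Delta)\times\Spec R$, which is smooth
over $R$. Push (\ref{form}) forward to $Q'\times\Gm$. The closure of its support in
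$Q'\times\Af^1$ is a finite image of $\Sigma\times\Af^1$. This closure is proper
over both factors, and on it $u=0$ if and only if $\zeta=0$. Take the coboundary
along this locus. Computing its trace through $Q'$ and through
$\Af^1\times\Spec R$ gives the two quantities in question.

The orders $\mathsf r$ in (\ref{wt}) supply exactly the multiplicities of 5.2. So
after averaging, the rest of the curve carries the classes $\Lambda$, and each node
carries the bivector $\sum e_\nu\otimes e^\nu$.

Suppose that the bridge carries the marking $s_i$. Then $\psi_i=\zeta y$. If $\psi$
is the cotangent class at the node on the rest of the curve, then
$\mathsf rh=\zeta-\psi$. The contribution is the integral of
$\Lambda_{g,n}(a)\prod_{j\ne i}\psi_j^{k_j}$ against
\[ \Res_{\zeta=0}\frac{y^{b(a_i)}(\zeta y)^{k_i}}{\zeta-\psi}\,\frac{d\zeta}\zeta
=\sum_{m\ge-1,\ k_i+m\ge0}\frac{t^{m+1}}{(m+1)!}\,(k_i+b(a_i))_{m+1}\,\psi^{k_i+m}.\]
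This gives the first sum on the right of (\ref{vir}).

Suppose that the bridge has two nodes. Let $\psi_\infty$ and $\psi_0$ be the
cotangent classes on the rest of the curve at the points attached to $\infty$ and
$0$. These points carry $e_\nu$ and $e^\nu$ respectively, and the bridge carries
$e_\nu$ at $0$. The weight of this term is
\[ \frac12\,\Res_{\zeta=0}\frac{y^{b_\nu}}{(\zeta-\psi_\infty)(-\zeta y-\psi_0)}\,
\frac{d\zeta}\zeta .\]
Put $m=k+l+1$. The coefficient of $\psi_\infty^k\psi_0^l$ is
\[ \frac{(-1)^{l+1}}2\Res_{\zeta=0}\frac{(1-t\zeta)^{l+1-b_\nu}}{\zeta^{m+2}}\,d\zeta
=\frac{(-1)^{l+1}}2\,\frac{t^{m+1}}{(m+1)!}\,(b_\nu-l-1)_{m+1}.\]
Since $(-1)^{l+1}(b-l-1)_{k+l+2}=(b)_{k+1}(1-b)_{l+1}$, this gives the second sum.
Comparing with Proposition 6.4, we obtain (\ref{vir}). \qed

\pt{7.6.} {\em Remark.} The coefficients of $t^0$ and $t^1$ in the same identity
are the string equation and the dimension constraint. For $W=\xi^2$ we have $D=0$
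and $b=1/2$, and (\ref{vir}) is the Witten -- Kontsevich theorem in the form
\cite[Theorem 3.1]{Gi}.

\sect{8. The conjugate grading.}

\pt{8.1. Proposition.} {\em There is an antilinear involution of $H$ which
preserves the sectors, exchanges $d$ and $\bar d$, and carries the classes
$\Lambda_{g,n}$ to their complex conjugates, up to a rescaling.}

\medskip

{\em Proof.} For $N_\gamma=0$ take complex conjugation on $H_\gamma=\CC$. For
$N_\gamma>0$ let $\PP$ be the weighted projective stack of $U_\gamma$, and
$T\subset\PP$ the smooth hypersurface $W_\gamma=0$. Let $\ell\to T$ be the
tautological line bundle. The map $\ell\to U_\gamma$ is proper, and $W_\gamma$
vanishes on $\ell$. Pull-back to $\ell$, followed by push-forward to the cohomology
of $(\Omega^\bullet_{U_\gamma},dW_\gamma\wedge)$, gives a $G$-equivariant map
\[ H^q_{\rm prim}(T,\Omega^p)\to\big(\Jac(W_\gamma)\,d\xi\big)_{q+1},
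\qquad p+q=N_\gamma-2 .\]
Here subscripts denote weights.

This map is injective. Indeed, it factors through the subcomplex
$\Omega^{p+1}_0\to\Omega^{p+2}_1\to\cdots$, whose top cohomology is the target.
Away from the origin this subcomplex resolves $\Omega^p_\PP(\log T)(-T)$. There the
map becomes the coboundary of
\[ 0\to\Omega^p_\PP(\log T)(-T)\to\Omega^p_\PP\to\Omega^p_T\to0,\]
whose kernel consists of ambient classes. By the theorem of Griffiths and
Steenbrink \cite{St}, source and target have the same dimension. Since
$J$-invariant forms have integer weights, $H_\gamma$ is identified with the
$G$-invariant primitive cohomology of $T$. Complex conjugation on the latter
exchanges the weights $q+1$ and $N_\gamma-q-1$, that is, $d$ and $\bar d$.

Pass to a finite \'etale cover of $B$ on which the $U_i$ are trivialized, and pull
$\{\alpha,\beta\}$ back along $\prod\ell_i\to\prod U_{\gamma_i}$. The potential
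becomes zero. The weight grading unrolls the push-forward of this factorization to
$B\times\prod T_i$ into a bounded complex of coherent sheaves. By the projection
formula and Riemann -- Roch \cite{CKS}, the map $c$ is induced by the Chern
character of that complex multiplied by Todd classes. This correspondence is an
algebraic cycle with rational coefficients, so it commutes with conjugation. \qed

\medskip

Conjugating (\ref{vir}), we get the same identity with $\bar d$ in place of $d$.
This completes the proof of Theorem 2.1.

\end{document}
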